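\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{pr}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{co}{Corollary}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\Qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{{\cal R}}
\newcommand{\MM}{{\cal M}}
\newcommand{\EE}{{\cal E}}
\newcommand{\TT}{{\cal T}}
\newcommand{\Tr}{\mathop{\rm Tr}}
\title{First Order Transitions in Ramified Potts Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
The tensor space representation of the ramified partition algebra
$P_n^{(\underline 2)}(Q_1,Q_2)$ carries the transfer matrices of a spin model with
$Q_1Q_2$ states and three Boltzmann weights. We study this model on the square
lattice, in a region of weights containing the Potts and face--cubic models at all
temperatures. We show that if $Q_1Q_2>4$ then every ergodic Gibbs state is either
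disordered, with locally uniformly bounded correlation length, or fully ordered,
with order parameter locally uniformly bounded below. The passage from disorder to
order is therefore first order. In particular this proves the long--standing
prediction that the planar $n$--component face--cubic model has a first order
transition for every $n\geq3$.

The proof uses neither integrability, self--duality nor the FKG inequality. It
combines a non--linear form of Gaussian domination with the non--amenability of a
tree of degrees $Q_1,Q_2$.
\end{abstract}

\section{Introduction}

Martin and Elgamal \cite{ME} introduced the ramified partition algebras in order to
extend the algebraic treatment of Potts transfer matrices to interactions of clock
type, and so to investigate the phase transitions of such models. For the two
element chain the models are as follows. Fix integers $Q_1,Q_2\geq2$. A spin is a
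pair $s=(\rho,\sigma)$ of an {\em inner} colour $\rho\in\{1,..,Q_1\}$ and an
{\em outer} colour $\sigma\in\{1,..,Q_2\}$. An edge has weight $W_0$ if its two spins
are equal, $W_1$ if they differ only in the inner colour, and $W_2$ if their outer
colours differ. In the notation of \cite{ME} an edge within a layer thus contributes
\[
W_2\,1+(W_1-W_2)(1,A^{ij})+(W_0-W_1)(A^{ij},A^{ij})
\]
to the transfer matrix. We call this the {\em ramified Potts model}. It is the
$(N_\alpha,N_\beta)$ model of Domany and Riedel \cite{DR}.

We work on $\Z^2$, with weights in the region
\[
\RR:\qquad 0<W_1\leq W_2<\frac{W_0+(Q_1-1)W_1}{Q_1}.
\]
The boundary $W_1=W_2$ is the ferromagnetic Potts model with $Q_1Q_2$ states. The
region also contains, for all $\beta>0$, the {\em face--cubic model} \cite{KL}, whose
spins are the vectors $\pm e_1,..,\pm e_n$, with weight $\exp(\beta s\cdot s')$.
Here $(Q_1,Q_2)=(2,n)$ and $(W_0,W_1,W_2)=(e^\beta,e^{-\beta},1)$. The case $n=3$ is
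the $Z_6$--symmetric model whose transfer matrix is built in \cite[\S4.1]{ME}.

For $n=2$ the face--cubic model is a pair of independent Ising models, so its
transition is continuous. Renormalization group calculations predict that the
transition is first order as soon as $n>2$ \cite{NRS}. The rigorous results of this
kind that we know of require many states \cite{LMR,CM} or high dimension \cite{BC},
except in the Potts case. There the threshold $Q=4$ is established
\cite{DST,DGHMT,RS}, using self--duality, the FKG inequality and the correspondence
with the six--vertex model. The face--cubic model with $n\geq 3$ is not self--dual,
and its transition temperature is not known.

We shall prove the prediction for all $n\geq3$, as part of the following result
(theorem~\ref{main}). {\em Let $Q_1Q_2>4$. For weights in a compact subset of $\RR$,
every ergodic Gibbs state either has exponentially decaying spin correlations, at a
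uniform rate, or favours one spin value over all others, by a uniform margin.} Hence
every path in $\RR$ from disorder to order contains a point at which the two
coexist. The example $n=2$ shows that the condition $Q_1Q_2>4$ is sharp.

Our starting point (\S\ref{prelim}) is a partial duality, which gives two Potts
models on dual lattices whose domain walls may not cross. This model, and the
coupling of its two percolation processes, are taken from Lis \cite{Lis} (cf.\
\cite{PV}). For $Q_1=Q_2=2$ it is the six--vertex model, which Glazman and Lammers
\cite{GL} showed to be delocalized in the region corresponding to $\RR$. We observe
that a long cluster interface can be traded for a set of vortices of a height
function, and we bound the cost of these by the method of McBryan and Spencer
\cite{MS}. Ordinary Gaussian domination \cite{FSS} shows only that a vortex is
suppressed by some small power of the distance to its neighbours (\S\ref{cost}).
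However, configurations lift to a tree, which is non--amenable exactly when
$Q_1Q_2>4$. In that case a local median in the tree is almost insensitive to single
spins (\S\ref{tree}). A non--linear form of Gaussian domination (\S\ref{tm}) lets us
use this median in place of the height, and the small power becomes as large as we
please. This is enough for a Peierls argument.

\section{Preliminaries}\label{prelim}

Put $a=W_2$, $b=(W_0-W_1)/Q_1$ and $c=b+W_1$. Then $\RR$ becomes
\begin{equation}\label{abc}
\max(a,b)<c\leq a+b .
\end{equation}
We fix a point of $\RR$. Constants $C$ may change from line to line. They depend only
on $Q_1,Q_2$ and the weights, and are uniform for weights near the fixed point.
Distances are measured in the supremum norm.

\subsection{A model on two sublattices}

Consider the $N\times N$ torus, with $N$ a power of 2. Its vertices and the centres
of its faces are called {\em sites}. A {\em corner} is the line segment from a vertex
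to the centre of an adjacent face. The corners cut the torus into square {\em tiles},
one for each edge, whose diagonals are that edge and its dual.

Colour the vertices by $\sigma\in\{1,..,Q_2\}$ and the faces by
$\tau\in\{1,..,Q_1\}$. Give a tile weight $c$ if its two vertices agree and its two
faces agree; $a$ if only the vertices differ; $b$ if only the faces differ; and $0$
if both differ. Write $Z$ for the partition function and $P$ for the probability
measure.

Given the colours, define edge sets $\xi\subseteq\omega$, independently from tile to
tile. An edge lies in both if its faces differ, and in neither if its vertices
differ. Otherwise it lies in $\omega$ with probability $b/c$ and in $\xi$ with
probability $(c-a)/c$. The inclusion can be arranged because $c\leq a+b$. Let
$\omega^*$ consist of the duals of the edges not in $\omega$. Writing
$\delta_\sigma,\delta_\tau$ for the indicators that the vertices, resp.\ faces, agree,
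the joint weight of a tile is
\begin{align}
b\,\delta_\sigma\ \mbox{ in }\omega,\qquad&
\delta_\tau\big((c-b)\delta_\sigma+a(1-\delta_\sigma)\big)\ \mbox{ not in }\omega;
\label{om}\\
a\,\delta_\tau\ \mbox{ not in }\xi,\qquad&
\delta_\sigma\big((c-a)\delta_\tau+b(1-\delta_\tau)\big)\ \mbox{ in }\xi.\label{xi}
\end{align}
Thus given $(\sigma,\omega)$ the clusters of $\omega^*$ have independent uniform
colours, and given $(\tau,\xi)$ so do the clusters of $\xi$. Note the symmetry
$(\sigma,\xi,a,Q_2)\leftrightarrow(\tau,\omega^*,b,Q_1)$.

The loops separating the clusters of $\omega$ from those of $\omega^*$ are called
{\em interfaces}. They cross corners at their midpoints, and each corner lies on
exactly one interface.

In the ramified Potts model, define $\omega$ by opening each edge with equal spins
independently with probability $1-W_1/W_0$. Given $(\sigma,\omega)$, the inner colours
of the clusters of $\omega$ are then independent and uniform.

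\begin{pr}\label{dual}
On the torus, the probabilities of any pair $(\sigma,\omega)$ in the ramified Potts
model and under $P$ differ by a factor at most $Q_1^2$.
\end{pr}
\pf Let $k(\cdot)$ count clusters. In the first model the weight is
$Q_1^{k(\omega)}$ times a factor $Q_1b\,\delta_\sigma$ for each open edge and a factor
$(c-b)\delta_\sigma+a(1-\delta_\sigma)$ for each closed edge. Compare with (\ref{om}),
using Euler's relation $|k(\omega)+|\omega|-k(\omega^*)-N^2|\leq1$. \Qed

By a {\em limit state} we mean a weak limit, as $N\to\infty$, of the translation
averages of measures $\nu_N$ on $(\sigma,\tau,\omega)$ whose relative entropy with
respect to $P$ is $o(N^2)$. A limit state is a Gibbs measure. Indeed $P$ is a product
measure given the outside of a family of separated boxes, so the mean conditional
relative entropy in a box of fixed size tends to zero. By the entropy inequality, an
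event with $P$--probability exponentially small in $N^2$ has $\nu_N$--probability
tending to zero.

\subsection{The tree and the height function}

A colouring of non--zero weight maps the sites to the complete bipartite graph on the
two sets of colours, and sends each tile to a contractible loop. On a simply connected
region it therefore lifts to a map $x\mapsto\hat x$ into the universal cover $\TT$ of
that graph. This tree has {\em vertex nodes} of degree $Q_1$ and {\em face nodes} of
degree $Q_2$. Removing an edge $H$ of $\TT$ leaves two half--trees: $H^+$, containing
the face end of $H$, and $H^-$.

Let $\epsilon(1)=1$, $\epsilon(2)=-1$ and $\epsilon(i)=0$ for $i>2$. Let $\chi(H)$ be
the product of the values of $\epsilon$ at the colours of the two ends of $H$. The
{\em height} $h$ is the function on $\TT$, defined up to a constant, that increases
by $\chi(H)$ from the vertex end of $H$ to its face end. We write $h(x)$ for
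$h(\hat x)$.

Let $g$ be the transposition of colours 1 and 2. Call an observable {\em even} if it
is unchanged when $g$ is applied to both $\sigma$ and $\tau$. Call it {\em doubly odd}
if it changes sign when $g$ is applied to $\sigma$ alone, and also when $g$ is applied
to $\tau$ alone. Height increments are doubly odd, hence even.

\subsection{Vortices}

Let $V$ be a set of corners of even size. A {\em twist} $\Gamma$ with {\em vortices}
$V$ is a double cover of the torus branched at their midpoints. There are four of
these. Concretely, we join the midpoints in pairs by cuts, and identify both kinds of
colour across a cut by means of $g$. Write $Z_\Gamma[X]$ for the sum of $X$ over
twisted colourings, with their weights. Even local observables make sense away from
$V$.

The height increments have zero circulation except around vortices. The two tiles
adjacent to a vortex assign opposite increments to that corner. So the anticlockwise
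circulation, or {\em charge}, of the vortex is $\pm2$ if both its sites have colours in
$\{1,2\}$. For $q\in\{\pm2\}^V$ let $Z_\Gamma[q]$ be the total weight of the twisted
colourings with charges $q$.

Let $E_V$ be the event, in the untwisted model, that every interface contains an even
number of the corners in $V$.

\begin{pr}\label{switch}
$P(E_V)\leq4\,(2Q_1Q_2)^{|V|}\max_{\Gamma,q}Z_\Gamma[q]/Z$.
\end{pr}
\pf On $E_V$ we may join the corners of $V$ in pairs by arcs of the interfaces. These
cuts meet no edge of $\omega$ or $\omega^*$. Hence $E_V$ is covered by the four events
$E_\Gamma$ that $\Gamma$ is trivial over every cluster of $\omega$ and of $\omega^*$.

Fix $\Gamma$, and first twist only the face colours. On $E_\Gamma$ each cluster of
$\omega^*$ still has $Q_1$ colourings, so by (\ref{om}) the weight of $(\sigma,\omega)$
is unchanged. Requiring the faces in $V$ to have colours in $\{1,2\}$ loses a factor
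at most $Q_1^{|V|}$.

In this half--twisted model define $\xi\subseteq\omega$ as before. On $E_\Gamma$ the
twist is trivial over the clusters of $\xi$. By (\ref{xi}) we may now twist the vertex
colours as well, without changing the weight of $(\tau,\xi)$. Requiring the vertices in
$V$ to have colours in $\{1,2\}$ loses at most $Q_2^{|V|}$. Thus
$\sum_qZ_\Gamma[q]\geq(Q_1Q_2)^{-|V|}Z\,P(E_\Gamma)$. \Qed

\section{Transfer matrix estimates}\label{tm}

Everything in this section holds equally with rows in place of columns.

\subsection{H\"older and chessboard bounds}

A {\em zigzag} is the cycle of corners formed by a column of vertices and an adjacent
column of faces. Between consecutive zigzags lies a {\em strip} of $N$ tiles, and there
are $2N$ strips. Each tile of a strip has two {\em control} sites, common to both
zigzags, while the remaining site of one zigzag is replaced by that of the next.

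Let $J$ denote the matrix with all entries 1. The tile acts on the colour of the
replaced site by a {\em gate}. If the controls agree, the gate is $(c-a)I+aJ$ or
$(c-b)I+bJ$, according as a vertex or a face is replaced, and we call the site
{\em movable}. Otherwise the gate is $bI$ or $aI$. By (\ref{abc}) all gates are
positive definite. The gates of a strip commute, and their product $G_k$ is the
transfer matrix of the strip. In terms of Schatten norms,
\[
Z=\Tr(G_1G_2)^N=\|G_1^{1/2}G_2^{1/2}\|_{2N}^{2N}.
\]

\begin{pr}\label{holder}
In a twisted model, replace the matrix $G_k$ of each strip by
$G_k^{1/2}X_kG_k^{1/2}$. The resulting trace has modulus at most
$C^{|V|}Z\prod_k\|X_k\|$. In particular $Z_\Gamma[1]\leq C^{|V|}Z$.
\end{pr}
\pf Trivialize the twist on each strip, so that the strip has either periodic or
$g$--twisted vertical boundary condition. On a zigzag the trivializations from its two
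sides differ by a permutation matrix $U_k$. This applies $g$ on a union of intervals,
whose ends are at vortices or at the place where the boundary condition is imposed.
The trace is that of $\prod_kX_kS_k$, with $S_k=G_k^{1/2}U_kG_{k+1}^{1/2}$.

Suppose the zigzag has no vortex. Then $U_k$ is $1$ or the global $g$, and
$\|S_k\|_{2N}^{2N}$ is either $Z$ or the partition function with a single horizontal
cut. The latter is at most $Z$: transferring in the other direction, it is the trace of
the unitary $g$ times a positive operator of trace $Z$.

If the zigzag has $j\geq1$ vortices, then $U_k^{-1}G_kU_k$ differs in $O(j)$ gates from
the strip matrix having the boundary condition of $G_{k+1}$. All these gates commute
and are invertible. So in both cases $\|S_k\|_{2N}\leq C^jZ^{1/2N}$. Now apply
H\"older's inequality for traces. \Qed

Let $L$ divide $N/2$, and cut the torus along lattice lines into $L\times L$
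{\em cells}. For an observable $\Phi$ supported in a closed cell, let $\Phi^{\rm ref}$
be the sum of its copies in all cells, obtained by repeated reflection. Put
\[
\Lambda(\Phi)=(L/N)^2\log P[\exp\Phi^{\rm ref}].
\]

\begin{pr}\label{chess}
Let $\Phi_B$ be even observables supported in the cells $B$, with $\Phi_B=0$ when $B$
contains a vortex. Then
\[
Z_\Gamma\Big[\exp\sum_B\Phi_B\Big]\leq C^{|V|}Z\exp\sum_B\Lambda(\Phi_B).
\]
\end{pr}
\pf We follow the usual proof of the chessboard estimate \cite{FILS}. A vertical cell
boundary bisects a strip, whose matrix we split as $G_k^{1/2}G_k^{1/2}$. The left side
is then the trace of a product of $n=N/L$ operators $K_j$, one for each column of
cells, so it is at most $\prod_j\|K_j\|_n$. Here
$\|K_j\|_n^n=\Tr(K_j^*K_j)^{n/2}$ is a twisted partition function in which the contents
of column $j$, including its vortices, are reflected into every column.

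Repeat this with rows. We obtain the geometric mean, over $B$, of twisted partition
functions in which the contents of $B$ are reflected into every cell. If $B$ contains
vortices, use proposition~\ref{holder}. If not, the twist has no vortices. Since
$\Phi_B$ is even, the twist can then be removed one direction at a time, using
$\Tr(gA)\leq\Tr A$ for positive $A$. \Qed

\subsection{Non--linear Gaussian domination}

Let $D$ be a power of 2. A {\em segment} consists of $2D$ consecutive sites of a
zigzag, running upward from a vertex $u$. We cut each zigzag into segments at the rows
divisible by $D$. A {\em filter} is an expression
\[
F=D\,(h(u)+\phi),
\]
where $\phi$ is a doubly odd function of the colours on a segment. The simplest filter
has $D=1$ and $\phi=0$.

Consider a segment and a strip through which it advances. Let $\Delta$ be the
increment of $F$. Recolouring a movable site moves its lift to another neighbour of the
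common lift of its controls, and moves no other lift. For a set $Y$ of movable sites of
the segment, let $|\nabla_YF|$ be the largest modulus of a mixed difference of $F$
obtained by recolouring each site of $Y$. Put
\[
\EE=\sum_{Y\neq\emptyset}C_1^{|Y|}\,|\nabla_YF|^2,
\]
where $C_1$ is a constant, depending only on the gates, specified below. Write
$\EE^-,\EE^+$ for its values before and after the strip.

\begin{pr}\label{gauss}
Assign a number $\lambda\in[-1,1]$ to each pair (segment, strip), with $\lambda=0$
whenever a vortex is within distance 2 of the segment. Then, with $C_F$ depending also
on $F$,
\[
Z_\Gamma\Big[\exp\sum\big(\lambda\Delta-\lambda^2(\EE^-+\EE^+)\big)\Big]
\leq C^{|V|}Z\exp\Big(C_F\sum|\lambda|^3\Big).
\]
\end{pr}
\pf Fix a strip, and fix the colours of all sites that are not movable. Up to a scalar
the strip matrix is then a tensor product over segments. Let $G=\bigotimes_yG_y$ be the
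factor for one segment, where $y$ runs over its movable sites. It has positive entries
and is positive definite. Regard $F$ as a diagonal matrix. Let $x,x'$ be the colourings
after and before the strip, so that $\Delta=F(x)-F(x')$. Define $\Omega$ by
\[
G(x,x')\,\Omega(x,x')=\tfrac12\,(GFG^{-1}FG-FGF)(x,x'),
\]
and let $M(x,x')=G(x,x')\exp(\lambda\Delta-\lambda^2\Omega)$. With $A=FG-GF$ we have
\[
AG^{-1}A=F^2G+GF^2-FGF-GFG^{-1}FG .
\]
Expanding the exponential therefore gives
\[
M=G+\lambda A+\tfrac12\lambda^2AG^{-1}A+O(\lambda^3).
\]
Hence $G^{-1/2}MG^{-1/2}=\exp(\lambda G^{-1/2}AG^{-1/2})+O(\lambda^3)$. As $A$ is
antisymmetric the exponential is orthogonal, so the norm is at most
$1+C_F|\lambda|^3$. (There are finitely many local situations, and constants added to
$F$ have no effect.) Proposition~\ref{holder} now gives the claim with $\Omega$ in
place of $\EE^-+\EE^+$.

It remains to bound $\Omega$. For a single site write
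\[
\frac{G_y(x_y,z)\,G_y^{-1}(z,z')\,G_y(z',x'_y)}{G_y(x_y,x'_y)}
=\delta_{z,x'_y}\delta_{z',x_y}+\kappa_y(z,z').
\]
Summing over $z$, or over $z'$, shows that both marginals of $\kappa_y$ vanish. Let
$C_1$ bound $\sum_{z,z'}|\kappa_y(z,z')|$ in all cases. Expand the product over $y$ in
the definition of $\Omega$, according to the set $Y$ of sites at which $\kappa_y$ is
chosen. The term $Y=\emptyset$ cancels $FGF$. In any other term the vanishing marginals
allow both copies of $F$ to be replaced by mixed differences. Thus
\[
|\Omega|\leq\tfrac12\sum_{Y\neq\emptyset}C_1^{|Y|}\,|\nabla_YF|(x)\,|\nabla_YF|(x')
\leq\EE^-+\EE^+ .
\]
\Qed

Conjugating a symmetric kernel by $e^{\lambda F}$ is a familiar device in heat kernel
bounds \cite{Davies}. What matters here is that the penalty $\EE$ is a local
observable, so that it may be small on average without being small pointwise.

\section{The cost of a vortex}\label{cost}

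Call $V$ {\em $R$--separated} if its corners are at mutual distance at least $R$. Fix
such a $V$, a twist $\Gamma$, and charges $q$ with $Z_\Gamma[q]>0$. Let $\nu$ be the
normalized twisted measure restricted to these charges, and put
$S=-\log(Z_\Gamma[q]/Z)$. By Jensen's inequality,
\begin{equation}\label{jensen}
\nu(X)\leq S+\log\big(Z_\Gamma[e^X]/Z\big)
\end{equation}
for every observable $X$. Our aim is a lower bound on $S$.

Choose a filter $F$, a number $K>0$, and a radius $r$ which is large compared with $D$
and $K$. Constants $C_*$ may depend on these choices, but not on $N$, $R$ or $V$. We may
assume $R>4r$, since for smaller $R$ the probability bounds sought below are trivial.
At the centres of the squares of the coarse lattice $D\Z^2$ define
\[
f(z)=K\sum_{v\in V}\frac{q_v}{2}\,\log^+\frac{R/4}{\max(|z-v|,r)} ,
\]
where $|z-v|$ is here the Euclidean distance. The summands have disjoint supports, and
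each is constant near its vortex.

For a coarse edge $e$, oriented rightward or upward, let $D\lambda_e$ be the value of
$f$ on the left of $e$ minus its value on the right. Assign $\lambda_e$ to the $2D$
steps in which a segment transverse to $e$ advances from one end of $e$ to the other.
At the ends we use the zigzags whose faces lie to the right of, or above, their
vertices. The increments $\Delta$ in these steps add up to $D$ times the increment of
$h+\phi$ along $e$.

Now sum over $e$. The contribution of $h$ is the sum, over coarse squares, of $f$ times
the circulation. Summing the contribution of $\phi$ by parts, we get
\begin{equation}\label{ident}
2K|V|\log\frac R{4r}=\sum\lambda\Delta+X_{\rm res},\qquad
X_{\rm res}=\sum_{u\in D\Z^2}\gamma_u\,(\phi_u^{\rm ver}-\phi_u^{\rm hor}).
\end{equation}
Here $\gamma_u$ is the mixed second difference of $f$ at $u$, and
$\phi_u^{\rm ver},\phi_u^{\rm hor}$ are the values of $\phi$ on the vertical and
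horizontal segments starting at $u$.

At distance $d$ from $V$ we have $|\lambda|\leq CK/d$. Both $\lambda$ and $\gamma$
vanish unless $r/2\leq d\leq R/2$. Furthermore
\begin{equation}\label{sums}
\sum|\lambda|^3\leq C_*|V|,\qquad \sum|\gamma_u|\leq CK|V|\log R,\qquad
\sum\gamma_u^2\leq C_*|V| .
\end{equation}
Apply (\ref{jensen}) and proposition~\ref{gauss} once in each direction. With
$X_{\rm pen}=\sum\lambda^2(\EE^-+\EE^+)$, summed over both directions, equation
(\ref{ident}) gives
\begin{equation}\label{master}
2K|V|\log R\leq2S+C_*|V|+\nu(X_{\rm pen})+\nu(X_{\rm res}).
\end{equation}

\begin{pr}\label{bare}
There are $\kappa>0$ and $C$ such that $P(E_V)\leq(CR^{-\kappa})^{|V|}$ for all
$R$--separated $V$.
\end{pr}
\pf Take $D=1$ and $\phi=0$. Then $X_{\rm res}=0$ and
$X_{\rm pen}\leq CK^2|V|\log R$. For small $K$, (\ref{master}) gives
$2S\geq|V|(K\log R-C)$. Now use proposition~\ref{switch}. \Qed

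\begin{pr}\label{finite}
There is a constant $C_0$ such that, in every limit state and for every power $R$ of 2,
the interface through a given corner has at least $8R^2$ corners with probability at
most $C_0R^{-\kappa}$.
\end{pr}
\pf The corners fall into $4R^2$ square grids of spacing $R$, each of size
$M=(N/R)^2$. Suppose that a fraction at least $p$ of all corners lie on interfaces with
at least $8R^2$ corners. From each such interface discard at most one corner in each
grid, so as to leave an even number in every grid. At least half of the corners
survive. Hence $E_V$ holds for some subset $V$ of some grid, with $|V|\geq pM/2$. By
proposition~\ref{bare} this has probability at most
\[
4R^2\sum_{k\geq pM/2}\binom Mk(CR^{-\kappa})^k
\leq4R^2\sum_{k\geq pM/2}(2eCR^{-\kappa}/p)^k .
\]
For $p=4eCR^{-\kappa}$ this is exponentially small in $N^2$, and the claim follows.
\Qed

Let $\MM$ be the set of all translation invariant Gibbs measures, at our fixed weights,
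that satisfy the bounds of proposition~\ref{finite}. It is compact, convex and
invariant under reflections, and it contains all limit states.

Consider any Gibbs measure in which all interfaces are finite. Then $\omega$ and
$\omega^*$ cannot both have an infinite cluster. Since $\xi\subseteq\omega$, almost
surely
\begin{equation}\label{alt}
\xi\mbox{ has no infinite cluster,\quad or\quad}\omega^*\mbox{ has no infinite cluster.}
\end{equation}
These are tail events. Conditioned on the first, the measure is invariant under
permutations of the vertex colours. Conditioned on the second, it is invariant under
permutations of the face colours. Consequently {\em every doubly odd local observable
has mean zero in such a measure.}

\section{Non--amenability}\label{tree}

From now on $Q_1Q_2>4$. Equivalently $1/Q_1<1-1/Q_2$, and we fix a closed interval $I$
of positive length contained in the open interval $(1/Q_1,\,1-1/Q_2)$.

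\subsection{Edges which bisect a window}

A {\em window} is a set of $n$ consecutive sites of a zigzag. For an edge $H$ of $\TT$
let $\theta^H$ be the fraction of the window lifting to $H^+$. Given a site $x$ and a
zigzag through it, let $B_n(x)$ be the event that $\theta^H\in I$ for some window of
$n$ sites containing $x$, and some edge $H$ incident to $\hat x$ or to a neighbour of
$\hat x$.

\begin{pr}\label{gap}
For each $\mu\in\MM$ we have $\mu(B_n(x))\to0$ as $n\to\infty$.
\end{pr}
\pf Sliding the window by $k$ sites changes $\theta^H$ by at most $k/n$. On enlarging
$I$ slightly, it is therefore enough to treat a single window, uniformly in its
position. By (\ref{alt}) and symmetry we may suppose that $\xi$ has no infinite
cluster.

Let $A$ be a cluster of $\xi$. The faces along its outer boundary are joined by duals
of edges not in $\xi$, so they have a common colour and a common lift $w(A)$. Let
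$\bar A$ be the set of sites which they enclose. A {\em rotation} of $A$ applies a
permutation to the vertex colours in $\bar A$, and a permutation fixing the boundary
colour to the face colours in $\bar A$. By (\ref{xi}) it preserves the weight. It fixes
the lifts outside $\bar A$, and moves those inside by an automorphism of $\TT$ fixing
$w(A)$. We may thus apply independent uniform rotations without changing $\mu$,
provided that they do not affect the choice of the clusters to be rotated.

List the clusters with $x\in\bar A$ in increasing order as $A_1,A_2,\ldots$, and put
$w_i=w(A_i)$. Then $w_{i-1}$ and $w_i$ are both adjacent to the lift of $A_i$. Call $i$
a {\em change} if they differ. The list is finite exactly when the dual of $\xi$ has an
infinite cluster, which is then unique. Otherwise the lists for any two sites
eventually coincide. So the following two cases do not depend on $x$.

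\smallskip
{\em Case 1: there are infinitely many changes.} Rotate the clusters at the first $m$
changes. Each rotation makes $w_{i-1}$ uniform among the $Q_2(Q_1-1)$ nodes at distance
2 from $w_i$. Seen from outside these clusters, $w_1$ is thus the end of an $m$--step
random walk on the face nodes. The transition operator of this walk is
$({\sf A}^2-Q_2)/(Q_2(Q_1-1))$, where ${\sf A}$ is the adjacency operator of $\TT$. Since
$\|{\sf A}\|=\sqrt{Q_1-1}+\sqrt{Q_2-1}$ \cite{Woess} and $(Q_1-1)(Q_2-1)>1$, its spectral
radius $\varrho$ is less than 1.

Note that $\hat x$ is within distance 2 of $w_1$. Let $z,z'$ be sites outside the
rotated region, so that the geodesic from $\hat z$ to $\hat z'$ is unaffected. The walk
can reach only $O(m)$ nodes within a given bounded distance of this geodesic. Hence the
geodesic contains one of the edges $H$ under consideration with probability at most
$Cm\varrho^m$.

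Now choose $z,z'$ independently and uniformly in the window. They are separated by $H$
with probability $2\theta^H(1-\theta^H)$. For fixed $m$, they lie outside the rotated
region with probability tending to 1 as $n\to\infty$. Letting $m\to\infty$ afterwards,
we see that $\theta^H(1-\theta^H)\to0$ in probability for all these $H$.

\smallskip
{\em Case 2: there are finitely many changes.} Let $w_\infty$ be the eventual value of
$w_i$, or the lift of the infinite dual cluster if there is one. It does not depend on
$x$. Fix $\ell$, and consider the outermost clusters among those of diameter at most
$\ell$. Call a site {\em good} if it lies in $\bar A$ for such a cluster with
$w(A)=w_\infty$, or if it lies in none of these sets and lifts to $w_\infty$. As
$\ell\to\infty$ the probability that we are in case 2 and a given site is not good
tends to zero. By translation invariance the same holds for the expected fraction of
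the window which is not good, uniformly in $n$.

Rotate all these clusters independently, except any with $x\in\bar A$. This fixes
$\hat x$ and $w_\infty$. Of the two half--trees $H^\pm$, consider the one not containing
$w_\infty$. If it is $H^-$, it lies in a single branch at $w_\infty$, so a rotated good
site lands in it with probability at most $1/Q_2$. If it is $H^+$, it lies beyond a
single node at distance 2 from $w_\infty$, and the probability is at most
$1/(Q_2(Q_1-1))\leq1/Q_1$. The variance of $\theta^H$ under the rotations is
$O(\ell/n)$. Letting $n\to\infty$ and then $\ell\to\infty$, we find that, up to an error
tending to zero in probability, either $\theta^H\geq1-1/Q_2$ or $\theta^H\leq1/Q_1$.
\Qed

\subsection{The median filter}

\begin{pr}\label{filter}
For every $\varepsilon>0$ there are a filter $F$ and an even local observable
$\eta\geq0$, with translates $\eta_u$, such that $\mu(\eta)\leq\varepsilon$ for all
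$\mu\in\MM$ and, for every segment in either direction,
\[
\EE\leq\sum_{u}\eta_u ,
\]
the sum being over the vertices of the segment.
\end{pr}
\pf Choose a polynomial $\psi$ with $\psi(0)=0$ and $\psi(1)=1$, such that
$|\psi'|^2\leq\varepsilon$ on $[0,1]$ outside a closed interval contained in the
interior of $I$. Let $\delta$ be a power of 2. For a segment of $2\delta$ sites starting
at $u$, regarded as a window, put
\[
F_\delta=\delta\Big(h(u)+\sum_H\chi(H)\big(\psi(\theta^H)-1_{\hat u\in H^+}\big)\Big).
\]
The sum has finitely many non--zero terms and is doubly odd, so $F_\delta$ is a filter.
(If $\psi$ were the step function at $\frac12$, then $F_\delta/\delta$ would be the
height of a median of the lifted window.) The changes in $h(u)$ and in the indicators
cancel, so the differences of $F_\delta$ are those of the formal sum
$\delta\sum_H\chi(H)\psi(\theta^H)$.

Recolouring a movable site $y$ changes $\theta^H$ for just two edges $H$, each by
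$\pm1/2\delta$. Both edges are incident to the lift of the controls of $y$. Hence for
large $\delta$
\[
|\nabla_yF_\delta|^2\leq\varepsilon+\|\psi'\|_\infty^2\,1_{B_{2\delta}(y)},\qquad
|\nabla_YF_\delta|\leq(2\delta)^{1-|Y|}\,\|\psi^{(|Y|)}\|_\infty .
\]
The second bound vanishes when $|Y|$ exceeds the degree of $\psi$. It shows that the
sets with $|Y|\geq2$ contribute at most a constant $C_\psi$, independent of $\delta$, to
$\EE$. Thus $\EE(F_\delta)\leq\sum_u\eta^\delta_u$, where
\[
\eta^\delta_u=\frac{C_\psi}{\delta}
+C_1\sum\big(\varepsilon+\|\psi'\|_\infty^2\,1_{B_{2\delta}(y)}\big).
\]
The last sum has eight terms: we take each of the four zigzags through $u$, with $y$
equal to $u$ or to the next site.

By proposition~\ref{gap}, $\limsup_\delta\mu(\eta^\delta)\leq8C_1\varepsilon$ for each
$\mu\in\MM$. The maps $\mu\mapsto\mu(\eta^\delta)$ are continuous and affine on the
compact convex set $\MM$. By the minimax theorem, some finite convex combination
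$\eta=\sum p_\delta\eta^\delta$, involving only large $\delta$, has
$\mu(\eta)\leq9C_1\varepsilon$ for all $\mu\in\MM$.

Let $D$ be the largest $\delta$ used. On a segment of $2D$ sites let $F$ be the sum over
$\delta$ of $p_\delta$ times the sum of $F_\delta$ over its $D/\delta$ subsegments. This
is a filter. Since $\EE$ is a convex function of $F$, it satisfies
$\EE\leq\sum_u\eta_u$. Finally rescale $\varepsilon$. \Qed

\subsection{Exponential decay of interfaces}

\begin{pr}\label{strong}
There are $C_*$, $N_0$ and a neighbourhood of the fixed weights in $\RR$ on which
$P(E_V)\leq(C_*R^{-3})^{|V|}$ for all $N\geq N_0$ and all $R$--separated $V$.
\end{pr}
\pf Take $K=8$ and a small $\varepsilon$, and let $F,\eta$ be as in
proposition~\ref{filter}. Choose the cell size $L$, a power of 2 and a multiple of $D$,
so large that those $\eta_u$ with $u$ in a given cell whose support leaves the cell have
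total supremum at most $\varepsilon L^2$. Take $r\geq 20L$. We bound the last two terms
of (\ref{master}).

We first consider $\Lambda(t\Phi)$, for a cell observable $\Phi$ and small $t>0$. By
convexity it is at most $t$ times the mean of $(L/N)^2\Phi^{\rm ref}$ under the measure
proportional to $\exp(t\Phi^{\rm ref})P$. Let $t\to0$ and $N\to\infty$, and let the
weights tend to the fixed ones, in any manner. These measures then have relative
entropy $o(N^2)$. Any limit of them is a periodic Gibbs measure whose translation
average lies in $\MM$. This has two consequences.

\smallskip
(i) Let $\Phi$ be the sum of the $\eta_u$ supported in the cell. The limiting mean is at
most $4\varepsilon L^2$, the factor 4 allowing for reflections. So
$\Lambda(t\Phi)\leq5\varepsilon L^2t$ for $t\leq t_0$, for $N\geq N_0$, and for weights in
a neighbourhood. Using $\Lambda(t\Phi)\leq t\|\Phi\|_\infty$ when $t>t_0$, we get
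\[
\Lambda(t\Phi)\leq5\varepsilon L^2t+C_*t^2\qquad(t\geq0).
\]

(ii) Let $\Phi=\sum\gamma_u(\phi^{\rm ver}_u-\phi^{\rm hor}_u)$, summed over the lower
left vertices $u$ of the coarse squares in the cell. It is supported in the closed cell
and is doubly odd, so its limiting mean is zero by the remark after (\ref{alt}). The
coefficient vectors with $\sum|\gamma_u|=1$ form a compact set. So in the same way
\[
\Lambda(\Phi)\leq\varepsilon\sum|\gamma_u|+C_*\sum\gamma_u^2 .
\]

By proposition~\ref{filter}, $X_{\rm pen}\leq\sum_Bt_B(\Phi_B+\varepsilon L^2)$. Here
$\Phi_B$ is as in (i), and $t_B\leq CK^2/d^2$ for a cell at distance $d$ from $V$, with
$t_B=0$ unless $r/4\leq d\leq R/2$. Thus $L^2\sum t_B\leq CK^2|V|\log R$ and
$\sum t_B^2\leq C_*|V|$. Combining (\ref{jensen}), proposition~\ref{chess}, (i), (ii) and
(\ref{sums}),
\begin{align*}
\nu(X_{\rm pen})&\leq S+C_*|V|+C\varepsilon K^2|V|\log R,\\
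\nu(X_{\rm res})&\leq S+C_*|V|+C\varepsilon K|V|\log R .
\end{align*}
NB, the constant $C$ does not depend on $\varepsilon$, $F$ or $L$. For small enough
$\varepsilon$, (\ref{master}) now reads $12|V|\log R\leq4S+C_*|V|$.
Proposition~\ref{switch} completes the proof. \Qed

\begin{theo}\label{decay}
Let $Q_1Q_2>4$, and let the weights lie in a compact subset of $\RR$. There is a
constant $C$ such that, in every limit state, the interface through a given corner has
diameter at least $n$ with probability at most $Ce^{-n/C}$.
\end{theo}
\pf By compactness proposition~\ref{strong} holds with uniform constants. Let $R$ be a
large constant and $n\geq12R$. Suppose that a fraction at least $p$ of the corners of the
torus lie on interfaces of diameter at least $n$. Choose $k=\lceil pN^2/Cn^2\rceil$ of
them at mutual distance more than $3n$.

On the interface through each one, take a maximal $R$--separated set containing it.
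This set is connected under steps of length at most $3R$. So it has a subset with the
same property, containing the chosen corner, of size $j=2\lfloor n/12R\rfloor$. This
subset lies within distance $n/2$ of the chosen corner. The union $V$ of the $k$ subsets
is $R$--separated, and $E_V$ holds.

There are at most $\binom{4N^2}k(CR^2)^{jk}$ such sets $V$. By
proposition~\ref{strong}, our supposition therefore has probability at most
\[
\big(Cn^2p^{-1}(C/R)^j\big)^k ,
\]
with $C$ independent of $R$. Fix $R\geq eC$ and take $p=2Cn^2e^{-j}$. The bound is then
$2^{-k}$, which is exponentially small in $N^2$. So in any limit state the density of
such corners is at most $p$. \Qed

\section{Application to the spin model}

\begin{theo}\label{main}
Let $Q_1,Q_2\geq2$ with $Q_1Q_2>4$, and let ${\cal K}\subset\RR$ be compact. There are
$C$ and $m>0$ such that, for all weights in ${\cal K}$, every translation ergodic Gibbs
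state $\mu$ of the ramified Potts model on $\Z^2$ is of exactly one of the following
types.

\smallskip\noindent
{\rm(D)} Each spin is uniformly distributed and, for all spin values $s,s'$ and all $x$,
\[
\big|\mu(s_0=s,\ s_x=s')-(Q_1Q_2)^{-2}\big|\leq Ce^{-|x|/C}.
\]
{\rm(O)} There is a spin value $s^*$ with $\mu(s_0=s^*)\geq\mu(s_0=s)+m$ for all
$s\neq s^*$.
\end{theo}
\pf Adjoin $\omega$ to $\mu$ as in \S\ref{prelim}. The extended measure is still
ergodic. Regard the spins in an $N\times N$ box as a configuration on the torus. All
three weights are positive, so this configuration has density at most $e^{CN}$ with
respect to the torus measure. By proposition~\ref{dual} we obtain, on adding $\tau$,
measures with relative entropy $O(N)$ with respect to $P$. Hence there is a limit state
with the same law of $(\sigma,\omega)$ as $\mu$, and we may use it to adjoin
$\xi\subseteq\omega$.

By theorem~\ref{decay}, the probability that a given point is surrounded by an interface
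of diameter at least $n$ is at most $Ce^{-n/C}$. It follows that there is exactly one
infinite cluster among those of $\omega$ and $\omega^*$. It also follows that a box of
some fixed size meets this cluster with probability at least $\frac12$. By ergodicity,
the infinite cluster is either almost surely dual or almost surely primal.

Suppose it is dual. Then $0$ and $x$ are connected in $\omega$, and a fortiori in $\xi$,
with probability at most $Ce^{-|x|/C}$. The clusters of $\xi$ have independent uniform
outer colours, and given $(\sigma,\omega)$ the clusters of $\omega$ have independent
uniform inner colours. This gives (D).

Suppose it is primal. Its spin $s^*=(\rho^*,\sigma^*)$ is almost surely constant, and
the origin belongs to it with probability $\vartheta\geq1/C$. Every infinite cluster of
$\xi$ lies within it, while the finite ones have uniform colours. So $\sigma^*$ has the
largest probability, $\pi$ say, of any outer colour. Finite clusters of $\omega$ have
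uniform inner colours. Therefore $s^*$ has probability $\vartheta+(\pi-\vartheta)/Q_1$,
and every other spin has probability at most $\pi/Q_1$. This gives (O), with
$m=1/2C$. \Qed

\begin{co}\label{path}
If $Q_1Q_2>4$, then every continuous path in $\RR$ from weights having a state of type
{\rm(D)} to weights having a state of type {\rm(O)} passes through weights having both.
\end{co}
\pf Each point of the path has a state of at least one type, so by connectedness it is
enough to show that both conditions are closed. Weak limits of translation invariant
Gibbs states are again such states, for the limiting weights. In a limit of states of
type (D) the bound in (D) persists. The spin frequencies are then almost surely uniform,
so the ergodic components are of type (D). A limit of states of type (O) has non--uniform
one--site distribution, so some ergodic component is of type (O). \Qed

\begin{co}
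For every $n\geq3$ the face--cubic model on $\Z^2$ has a first order transition. That
is, there is $\beta_c\in(0,\infty)$ such that for $\beta<\beta_c$ all ergodic states are
disordered, with correlation length bounded uniformly in $\beta$, while at $\beta_c$ a
disordered state with finite correlation length coexists with at least $2n$ ordered
states.
\end{co}
\pf For small $\beta$ there is a unique Gibbs state, with uniform exponential decay, by
Dobrushin's criterion. For large $\beta$ there are ordered states, by the Peierls
argument. Let $\beta_c$ be the infimum of the $\beta$ having a state of type (O). Apply
theorem~\ref{main} and the closedness proved in corollary~\ref{path}. The symmetry group
is transitive on the $2n$ spin values. \Qed

\section{Discussion}

Theorem~\ref{main} also excludes, throughout $\RR$, a partially ordered phase in which
only the outer colour orders. The hypothesis $Q_1Q_2>4$ entered only in \S\ref{tree}.
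When $Q_1=Q_2=2$ the tree is a line, the interval $I$ does not exist, and only the power
law of proposition~\ref{bare} survives, in agreement with \cite{GL}. On the boundary
$W_1=W_2$ we recover the discontinuity of \cite{DGHMT,RS} for composite $Q>4$, without
using the location of the transition.

Several questions remain. Our constants come from compactness arguments, so we obtain
no numerical bound on the correlation length. We have shown coexistence and a jump of
the order parameter, but not that the energy jumps, nor that the face--cubic model has
only one transition temperature.

For $W_1>W_2$ the inclusion $\xi\subseteq\omega$ is reversed, and
proposition~\ref{switch} is no longer available. In that region a partially ordered
phase is expected, and the two levels may order separately and continuously. We expect
that for $Q_1Q_2>4$ they still cannot become critical together, but we have not proved
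this. The same question arises for the longer chains and the general posets of
\cite{ME}. Finally, the argument is essentially planar, and it leaves open the three
dimensional models that motivated that paper.

\end{document}
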